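\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}

\title[On smooth fibering with 4-dimensional fibers]{On smooth fibering with 4-dimensional fibers \\ and the Gromoll filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem*{unthm}{Theorem}
\newtheorem*{uncor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{unrem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\cs}{\mathrm{cs}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Diff}{\mathrm{Diff}}
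\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\bdry}{\partial}
\newcommand{\x}{\times}

\begin{document}

\begin{abstract}
We prove that no exotic 7-sphere arises from a family of
diffeomorphisms of the 4-disc. This determines the Gromoll filtration
of $\Theta_7$. In every dimension, a homotopy sphere which arises in
this way bounds a spin manifold, and it cannot be a non-trivial
element of $bP_{4m}$. As an application, every smooth bundle of
homotopy 4-spheres over $S^3$ has total space $S^3 \x S^4$, and in
infinitely many dimensions there are smooth $S^4$-block bundles over
spheres which are homeomorphic to products but do not fiber with fiber
$S^4$. The proof fills in the total space by a moduli space of
$\SU(2)$-instantons and computes the characteristic numbers of this
filling by means of $\SU(3)$-instantons.
\end{abstract}

\maketitle

\section{Introduction}

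Farrell \cite{Farrell} decided when a closed manifold of dimension at
least six fibers over the circle. His method stops when the fiber has
dimension four. Khan \cite[Theorems 5.6, 5.8]{Khan} reached that
dimension for several families of fibers by asking only for an
$s$-block bundle, in most cases a topological one. He observed that
the smooth problem stays open even for simply connected fibers
\cite[Remark 5.7]{Khan}. Surgery produces block bundles, so the
underlying question is which smooth block bundles with 4-dimensional
fibers are fiber bundles.

Here we take the simplest fiber, $S^4$, and let the base be a sphere
of any dimension. For $\Sigma$ in the group $\Theta_{k+4}$ of homotopy
spheres, the manifold $(S^k \x S^4) \# \Sigma$ is homeomorphic to the
product and is a smooth block bundle over $S^k$. Since $\Theta_5 =
\Theta_6 = 0$, the first case of interest is $k=3$. Whether these
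manifolds fiber is governed by a problem going back to Gromoll
\cite{Gromoll}. A $(j-1)$-parameter family of diffeomorphisms of
$D^{n-j}$ is a diffeomorphism of $D^{n-1}$, and so it defines a twisted
sphere. The \textbf{Gromoll filtration} of $\Theta_n$ is
\[
\Gamma^n_j := \mathrm{Im}\left(\pi_{j-1}\Diff_\bdry(D^{n-j})
\longrightarrow \Theta_n\right).
\]

Cerf \cite{Cerf} proved that $\Gamma^n_2 = \Theta_n$ for $n \geq 7$.
Hatcher's proof of the Smale conjecture \cite{Hatcher} gives
$\Gamma^n_{n-3}=0$. Antonelli--Burghelea--Kahn \cite{ABK} found exotic
spheres deep in the filtration, and Crowley--Schick--Steimle
\cite{CSS} found spheres with non-zero $\alpha$-invariant which come
from $D^6$. The 4-disc corresponds to $\Gamma^n_{n-4}$. Hatcher's
argument has no analogue there, because $\Diff_\bdry(D^4)$ is not even
rationally contractible, by Watanabe \cite{Watanabe}. Weiss
\cite{WeissPinch} showed that the Milnor generator of $\Theta_7 =
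\Z/28$ is not in $\Gamma^7_3$. To our knowledge this subgroup has
remained undetermined; compare the table in the appendix of
\cite{CSS}.

\subsection{Examples of fibers}

We allow exotic fibers at no extra cost; see \cite{Verjovsky} for an
account of recently proposed examples. Assume:

\begin{hyp}\label{Hyp_Bundle}
Suppose $\pi: E \to B = S^k$ is a smooth oriented fiber bundle, where
$k \geq 3$, such that:
\begin{enumerate}
\item the fiber $X$ is a closed homotopy 4-sphere, and
\item $E$ contains a trivial subbundle $B \x D$, where $D \subset X$
is a 4-disc.
\end{enumerate}
\end{hyp}

The clutching map of such a bundle is a diffeomorphism, relative to
the boundary, of $D^{k-1} \x (X - \mathrm{int}\,D)$. This manifold is
a disc, by the $h$-cobordism theorem. Hence $E \cong (S^k \x X) \#
\Sigma_\pi$ for a homotopy sphere $\Sigma_\pi \in \Theta_{k+4}$. For
$X=S^4$, the spheres $\Sigma_\pi$ are exactly the elements of
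$\Gamma^{k+4}_k$.

\subsection{Main results}

The central theorem provides a coboundary for $\Sigma_\pi$.

\begin{unthm}[\ref{Thm_Coboundary}]
Assume Hypothesis \ref{Hyp_Bundle}. Then $\Sigma_\pi$ bounds a compact
spin manifold $W$. If $k+4 = 4m-1$, then $W$ can be chosen so that its
signature and all its decomposable Pontryagin numbers vanish.
\end{unthm}

\begin{uncor}[\ref{Cor_Gromoll}]
The $\alpha$-invariant vanishes on $\Gamma^n_{n-4}$ for all $n \geq
7$, and $\Gamma^{4m-1}_{4m-5} \cap bP_{4m} = 0$ for all $m \geq 2$. In
particular, the Gromoll filtration of $\Theta_7$ is
\[
\Z/28 = \Gamma^7_1 = \Gamma^7_2 \supset \Gamma^7_3 = 0.
\]
\end{uncor}

There are two fibering theorems. The first holds in infinitely many
dimensions, and the second is a complete answer in the first case.

\begin{unthm}[\ref{Thm_NoFibering}]
Let $k \geq 3$ and $\Sigma \in \Theta_{k+4}$. Suppose that
$\alpha(\Sigma) \neq 0$, or that $k+4=4m-1$ and $0 \neq \Sigma \in
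bP_{4m}$. Then $(S^k \x S^4) \# \Sigma$ is not the total space of a
smooth $S^4$-bundle over $S^k$.
\end{unthm}

\begin{unthm}[\ref{Thm_Seven}]
A closed smooth 7-manifold fibers smoothly over $S^3$, with fiber a
homotopy 4-sphere, if and only if it is diffeomorphic to $S^3 \x S^4$.
\end{unthm}

\begin{unrem}
We do not decide whether $\Gamma^n_{n-4}$ vanishes for $n > 7$. The
Kervaire spheres, and the part of $\mathrm{coker}\,J$ not seen by
$\alpha$, remain. Nor do we settle the smooth problem over the circle
for the fibers considered in \cite{Khan}.
\end{unrem}

\subsection{Techniques}

Following Donaldson \cite{Donaldson}, the charge one
$\SU(2)$-instantons on the fibers form a manifold $Z$ with boundary
$E$. Baraglia \cite{Baraglia} used this parametrized moduli space to
study tautological classes. We show that the relative characteristic
numbers of $Z$ depend on only two quantities: a Chern number
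$u^m[Z]$, and an eta invariant $w$ of the bundle.

The new step is that $\SU(3)$-instantons force both quantities to
vanish. Irreducible $\SU(3)$-instantons of charge one cannot
concentrate, by an index count of Atiyah--Hitchin--Singer \cite{AHS}.
So their moduli space is a null-cobordism of the link of $Z$. The idea
of extracting Segre numbers from such a link comes from the
$\SO(3)$-monopole program of Pidstrigach--Tyurin \cite{PT} and
Feehan--Leness \cite{FL}. Finally, the adiabatic limit theorems of
Bismut--Cheeger \cite{BC} and Dai \cite{Dai} convert $w=0$ into the
vanishing of the signature of $Z$.

\section{Five-dimensional moduli on 4-spheres}\label{Sec_Moduli}

Assume Hypothesis \ref{Hyp_Bundle}. Cohomology has real coefficients
unless stated otherwise. Let $T$ be the vertical tangent bundle and
$S^\pm$ its spinor bundles. Choose metrics on the fibers. This and all
later choices on $E$ are to be independent of $b \in B$ near $B \x D$.

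Fix closed discs $D_0 \subset \mathrm{int}\,D_1$ and $D_1 \subset
\mathrm{int}\,D$. Fix a smooth map $\phi: E \to S^4$ which has degree
one on the fibers and is constant outside $B \x D_0$. Let $y$ be the
pullback of the round volume form of total volume one. Then $H^*(E)$ is
free over $H^*(B)$ on $1$ and $y$, and $e(T) = 2y$, $p_1(T)=0$.

For a unitary connection $A$ on a bundle $U$ over a fiber, put
\[
\cD_A := (d_A^*, \sqrt2\, d_A^+): \Omega^1(U) \longrightarrow
\Omega^0(U) \oplus \Omega^+(U).
\]
This is a Dirac operator twisted by $S^+ \otimes U$. Its index density
is $\omega\,\ch(U)$, where
\begin{equation}\label{Eqn_Density}
\omega := -\hat{A}(T)\,\ch(S^+), \qquad [\omega] = -(2+y) \in H^*(E).
\end{equation}
So its index is $2c_2(U) - \mathrm{rank}\,U$. If $A$ is
anti-self-dual, then its kernel is $H^1_A$ and its cokernel is $H^0_A
\oplus H^+_A$, for any metric in the conformal class. We write $V$ and
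$\ad$ for the standard and adjoint representations of $\SU(2)$. Their
Dynkin indices are $d_V = 1$ and $d_\ad = 4$.

An \textbf{instanton} is an anti-self-dual connection on a fiber, with
group $\SU(2)$ or $\SU(3)$ and with $c_2=1$. We use the following
classical facts \cite{AHS, Donaldson, FU} \cite[Chapters 4, 7, 8]{DK}.
The estimates in their proofs are uniform over the compact base $B$.

\begin{enumerate}
\item[(I1)]
A sequence of instantons has a subsequence which either converges
modulo gauge or concentrates at one point $x \in E$. In the second case
it converges to the trivial connection away from $x$. After rescaling,
it converges to the standard instanton on $T_x \cup \infty$, plus a
trivial line in the case of $\SU(3)$.

\item[(I2)]
Sufficiently concentrated $\SU(2)$-instantons are regular. Their center
$x$ and scale $\lambda$ identify them diffeomorphically with a collar
$E \x (0,\lambda_0]$, whose complement is relatively compact.
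\end{enumerate}

The center and scale are defined by integrals of the curvature over a
ball of radius $O(\lambda)$. Their derivative along the fiber,
normalized by $\lambda$, is a linear map $\Phi: \Omega^1(\ad) \to T_x
\oplus \R$. It is supported in that ball, vanishes on the image of
$d_A$, and is an isomorphism on $H^1_A$.

\subsection{The model at the boundary}

Given $x \in E$, flatten the metric on a small ball about $x$, and
change it conformally so that the fiber is the union of three parts:
an \textbf{inner piece}, which is a ball in $T_x$; a \textbf{neck}
$S(T_x) \x [-\ell,\ell]$; and an \textbf{outer piece}. The
\textbf{model bundle} is the product bundle with fiber $S^+_x$ on the
neck and the outer piece. On the inner piece it carries the standard
instanton, cut off at a large fixed radius.

In this metric and a suitable gauge, a concentrated instanton with
center $x$ is uniformly close to the model for a suitable $\ell$
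\cite[\S 7.3]{DK}. The error is as small as we like if the scale and
the flattened ball are small and the cutoff radius is large.

Define three augmented operators. On the model bundle let $F_V :=
\cD$. On its adjoint bundle let $F_\ad := (\cD,\Phi)$. On the trivial
line let $F_0(a,t) := \cD a + t\psi$, where $t$ is a scalar and $0 \neq
\psi \geq 0$ is a function supported in the inner piece. Let $s$ be the
neck coordinate, increasing towards the outer piece and extended to be
constant on both pieces. Fix $0<\delta<1$.

\begin{lem}\label{Lem_Neck}
For large $\ell$, the operators $e^{\delta s} F e^{-\delta s}$, for $F
= F_V, F_\ad, F_0$, are invertible. The norms of the inverses are
bounded independently of $\ell$, $x$, and the two cutoffs.
\end{lem}

\begin{proof}
As $\ell \to \infty$, each piece acquires a cylindrical end. The weight
forces decay on the inner piece and allows slow growth on the outer
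one. The only indicial root of $\cD$ in $(-1,1)$ is zero. With the
decaying weight, the kernel and cokernel are $H^1$ and $H^0 \oplus H^+$
of the conformal compactification \cite[Chapter 3]{DonaldsonFloer}.

On the inner piece $H^+=0$. The pair $(H^0,H^1)$ is $(0,0)$ for $V$,
is $(0,T_x \oplus \R)$ for $\ad$, and is $(\R,0)$ for the trivial line.
The augmentations remove exactly these spaces. On the outer piece the
connection is trivial and $b_1=b_+=0$. Passing to the growing weight
raises the index of the untwisted operator from $-1$ to $0$ and removes
the constants from the cokernel.

Hence both limiting operators are invertible. The two cutoffs change
them only slightly in norm. Patching their inverses, with functions of
slope $O(1/\ell)$, gives an inverse up to an error $O(1/\ell)$.
\end{proof}

\begin{cor}\label{Cor_Concentrated}
Let $\lambda_0$ be sufficiently small.
\begin{enumerate}
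\item
For the $\SU(2)$-instantons of scale $\lambda_0$, the families $F_V$
and $F_\ad$ over $E$ are invertible. They are homotopic, through
invertible families, to the model families for any large $\ell$.
\item
Every sufficiently concentrated $\SU(3)$-instanton is reducible.
\end{enumerate}
\end{cor}

\begin{proof}
For an anti-self-dual connection, the invertibility of these operators
is not affected by a conformal change of metric. After that change,
they are small perturbations of the models. This proves (1).

For (2), the operator on the rank 3 bundle, augmented in $\Omega^0$, is
a small perturbation of $F_V \oplus F_0$. So $d_A^+$ is surjective and
$H^+_A=0$. The index of $\cD_A$ is $2-3<0$, hence $H^0_A \neq 0$.
\end{proof}

\subsection{The coboundary}

There are no reducible $\SU(2)$-instantons, since $H^2(X;\Z)=0$. Remove
from the parametrized moduli space the instantons of scale less than
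$\lambda_0$. What remains is compact, and it is regular near its
boundary. Apply a small generic perturbation of finite rank, supported
near this compact set and away from the boundary. We obtain a compact
manifold $Z$ of dimension $k+5$, with $\bdry Z = E$ and a map $Z \to B$
extending $\pi$. We arrange that the metrics and the perturbation are
constant over some disc in $B$. Put $\cY := Z \x_B E$.

\begin{prop}\label{Prop_Z}
There is a universal $\SU(2)$-bundle $\bV$ over $\cY$, and the manifold
$Z$ is spin. Write $c_2(\bV) = u + y$, with $u \in H^4(Z)$. Then all
real characteristic classes of $TZ$ and of $\Ind\,\cD_V$ are
polynomials in $u$. Moreover
\[
c_2(\Ind\,\cD_V) = -\tfrac23 u, \qquad u|_E = 0.
\]
\end{prop}

\begin{proof}
A universal $\SO(3)$-bundle exists. Locally over $Z$ it lifts to
$\SU(2)$, with transition maps defined up to sign. The spin Dirac
operator coupled to such a lift is real and has index $-1$. So $-1$
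acts by $-1$ on its real determinant line. Tensoring the local lifts
with these lines gives $\bV$. Over $\bdry Z$ it is isomorphic to the
model bundle, as $H^1(E;\Z/2)=0$.

Stably, $TZ = \Ind\,\cD_\ad$. We test $w_1$ and $w_2$ on a closed
surface mapped into $Z$. Over it the family of fibers is trivial,
because $B$ is 2-connected. In $KSp(X)$, the bundle $S^+$ is a trivial
quaternionic line plus a multiple of the generator supported at a
point. Therefore $\Ind\,\cD_\ad$ is a quaternionic virtual bundle plus
a multiple of $\ad\,\bV$ at that point. Both are spin.

For a representation $R$, write $\ch\,R(\bV) = f_R(c_2\bV)$. The
families index theorem and \eqref{Eqn_Density} give
$\ch\,\Ind\,\cD_R = -2f_R'(u) - f_R(u)$. Since $f_V(c) = 2 - c + c^2/12
- \cdots$, we find $c_2(\Ind\,\cD_V) = -2u/3$. This class vanishes on
$E$, where $\cD_V$ is invertible.
\end{proof}

By Corollary \ref{Cor_Concentrated}, the family $\cD_V$ has a relative
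index
\[
N \in K(Z,\bdry Z).
\]
A product of two or more classes in $H^*(Z,\bdry Z)$ depends only on
their images in $H^*(Z)$. So, if $\dim Z = 4m$, the number $u^m[Z]$ is
well defined. Every decomposable characteristic number formed from
$TZ$, $N$ and $u$ is a multiple of it.

\section{Vanishing of Segre numbers}\label{Sec_Segre}

In this section and the next, $k=4m-5$ with $m \geq 2$. Thus $\dim Z =
4m$.

\begin{thm}\label{Thm_Segre}
There is an orientation of $Z$ for which
\[
u^m[Z] = 0 \qquad\text{and}\qquad \ch_{2m}(N)[Z]=0.
\]
\end{thm}

\begin{proof}
\emph{First, we describe the $\SU(3)$ moduli space.} A reducible
$\SU(3)$-instanton is the sum of an $\SU(2)$-instanton and a trivial
line. Its stabilizer is a circle. By (I1) and Corollary
\ref{Cor_Concentrated}(2), the parametrized moduli space is compact
once we remove the reducibles of scale less than $\lambda_0$.

Near the reducibles, the connections fixed by the circle have group
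$\mathrm{S}(\mathrm{U}(2) \x \mathrm{U}(1))$. For these the equation
splits into the $\SU(2)$ equation and the abelian equation $d^+a=0$,
which is non-degenerate. Extend the perturbation of Section
\ref{Sec_Moduli} equivariantly. Since it is small, compactness
persists, and the reducible solutions now form $Z$. The normal
directions are $\Omega^1(\bV)$. The circle acts on them by scalars, and
the normal linearization has index $N$.

Equivariant Lyapunov--Schmidt reduction gives complex vector bundles
$N_1,N_0$ of equal rank over $Z$, and an equivariant map $\kappa$ from
a neighborhood of the zero section of $N_1$ to $N_0$. The derivative of
$\kappa$ along the zero section is an isomorphism over $\bdry Z$ and
represents $N$. Near $Z$, the moduli space is
$\kappa^{-1}(0)/\mathrm{U}(1)$.

\emph{Second, we construct a cobordism.} Remove a tube of small radius
about $Z$. On its boundary $\mathbb{P}(N_1)$, the map $\kappa$ is a
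section of $\mathcal{O}(1) \otimes N_0$. This section is homotopic to
its linear part through sections which do not vanish over $\bdry Z$.
The rest of the moduli space is compact and irreducible. A generic
perturbation makes it a compact manifold of dimension $k+4 = 4m-1$. Its
boundary is the closed manifold $\Lambda \subset \mathbb{P}(N_1)$ cut
out by the perturbed section.

The framed configuration space is a fibration over $B$ whose fiber is a
component of $\Omega^3\SU(3)$. It is simply connected, since
$\pi_4\SU(3)=0$. So the determinant line is orientable, and this
orients the cobordism. Together with the complex orientations of $N_1$
and $N_0$, it also orients $Z$. By the definition of the relative Segre
classes $s(N) = c(N)^{-1}$, we have
\begin{equation}\label{Eqn_Segre}
\int_\Lambda c_1(\mathcal{O}(1))^j\, u^i = \pm\, s_{j+1}(N)\, u^i\,[Z],
\qquad 2j+4i = 4m-2.
\end{equation}

\emph{Finally, we extend the integrands.} The real Chern classes of the
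universal $\mathrm{PU}(3)$-bundle are defined over the whole cobordism.
Over $\Lambda$ this bundle is formally $(\bV \otimes L) \oplus L^{-2}$,
where $L^3 = \mathcal{O}(\pm 1)$. Put $h = c_1(L)$ and $c = c_2(\bV)$.
Then
\[
c_2 = c - 3h^2, \qquad c_3 = -2h(c+h^2).
\]
Integrating $c_3$ over the fiber gives $-2h$. Restricting $c_2$ to a
constant section of $B \x D$ gives $u - 3h^2$. Hence $h$ and $u$ extend
over the cobordism, and all the numbers \eqref{Eqn_Segre} vanish.

The case $j=1$ gives $c_2(N)u^{m-1}[Z]=0$. So $u^m[Z]=0$, by
Proposition \ref{Prop_Z}. The case $j=2m-1$ gives $s_{2m}(N)[Z]=0$. Now
$s_{2m}$ is a non-zero multiple of $\ch_{2m}$ modulo decomposables, and
the decomposable numbers are multiples of $u^m[Z]$.
\end{proof}

\section{The signature of the moduli space}\label{Sec_Signature}

Orient $Z$ as in Theorem \ref{Thm_Segre}, and $E$ as its boundary.

\begin{thm}\label{Thm_Signature}
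The signature of $Z$ is zero.
\end{thm}

We first reduce to the following situation.

\begin{hyp}\label{Hyp_Framed}
Suppose there is an isomorphism $T \cong \phi^*TS^4$ which is
independent of $b$ near $B \x D$.
\end{hyp}

Such an isomorphism exists over the union of $B \x D$ and one fiber.
The obstruction to extending it lies in the finite group
$\pi_{4m-2}\SO(4)$. So it vanishes after pullback by a map $\rho: B \to
B$ of suitable degree $d>0$.

Let $B_0$ be the disc over which $Z$ is a product $B_0 \x Z_0$. Choose
$\rho$ to send each of $d$ disjoint discs diffeomorphically onto the
closure of $B - B_0$, and everything else into $B_0$. Then $\rho^*Z$ is
the union of $d$ copies of $Z|_{B-B_0}$ and a product with $Z_0$. The
corners are copies of $S^{k-1} \x X$, which has no homology in odd
degrees. The product pieces have signature zero. By Wall's additivity
theorem \cite{Wall}, $\sigma(\rho^*Z) = d\,\sigma(Z)$. The two numbers
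in Theorem \ref{Thm_Segre} are also multiplied by $d$. Thus we may
assume Hypothesis \ref{Hyp_Framed}.

Let $\nabla'$ be the connection on $T$ pulled back from the round
$S^4$. Then $\omega(\nabla') = -(2+y)$ as a form. The trivializations
of $TS^4 \oplus \R$ and $TB \oplus \R$ give a stable framing $f$ of
$E$. They also trivialize the target of $\Phi$. So $F_\ad$ has a
relative index $I_\ad$, which by (I2) is the complexified stable
tangent bundle of $Z$ relative to $f$. Write $I_V := N$.

\subsection{Eta forms}

We recall the theory of Bismut--Cheeger \cite{BC}, with perturbations
as in Melrose--Piazza \cite{MP}. Let $F$ be a family of operators $\cD$
over a closed manifold $M$, twisted by a bundle $U$ with connection on
the total space. Suppose $F$ has been made invertible by an
augmentation of finite rank. Let $\mathbb{A}_t$ be the Bismut
superconnection, with the augmentation switched on for $t \geq 1$. The
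eta form is the normalized integral
\[
\tilde\eta(F) = \int_0^\infty \mathrm{str}\left(\dot{\mathbb{A}}_t\,
e^{-\mathbb{A}_t^2}\right) dt.
\]
It has the following properties.
\begin{enumerate}
\item[(E1)]
Suppose the family extends over a compact oriented manifold $P$ with
boundary $M$. Then the relative Chern character of its index, evaluated
on $P$, is the integral of the local index form minus
$\int_M\tilde\eta(F)$. The local index form includes the Chern
character form of the augmenting bundle.
\item[(E2)]
Modulo exact forms, $\tilde\eta(F)$ does not change if the operator
used for $t \geq 1$ is deformed through invertible operators by bounded
perturbations.
\item[(E3)]
The form $\tilde\eta(F)$ is natural under pullback. Tensoring $F$ with
a bundle on $M$ multiplies it by the Chern character form of that
bundle.
\end{enumerate}

The local index form uses a connection $\nabla$ on $T$, determined by
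the metrics and the horizontal distribution. Let $\cs$ be the
transgression form with $d\,\cs = \omega(\nabla) - \omega(\nabla')$,
and put
\[
\hat\eta(F) := \tilde\eta(F) - \int_{\mathrm{fiber}} \cs \wedge \ch(U).
\]
By (E1) on $M \x [0,1]$, the integral of $\hat\eta(F)$ is unchanged when
the metrics and the horizontal distribution vary, as long as $F$ stays
invertible. The untwisted operator $F_0$ is invertible for every metric
and every non-zero $\psi \geq 0$. So we obtain a number
\[
w := \int_B \hat\eta(F_0).
\]

By Corollary \ref{Cor_Concentrated}, we may attach a collar to $Z$ so
that the boundary family is the model, with $\ell$ as large as we like.
Give the neck and the inner piece the horizontal distribution and
connections induced by $\nabla'$. As a geometric family over $E$, these
two parts are then pulled back by $\phi$ from $S^4$. For $R = V$ or
$\ad$, property (E1) and Stokes' theorem give
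\begin{equation}\label{Eqn_Relative}
\ch_{2m}(I_R)[Z] = -\int_\cY (2+y)\,\ch\,R(\bV) - \int_E \hat\eta(F_R).
\end{equation}
We evaluate the two terms in turn.

\begin{lem}\label{Lem_Boundary}
As $\ell \to \infty$, the integral $\int_E \hat\eta(F_R)$ tends to
$d_R\, w$.
\end{lem}

\begin{proof}
Put $U := R(S^+)$, a bundle with connection on $E$ pulled back from
$S^4$. On the neck and the outer piece, $F_R$ agrees with $F_0 \ot U$.

There are two inner pieces to consider: that of $F_R$ and that of $F_0
\ot U$. There are also two outer pieces, both twisted by $U$: that of
$X$ and that of the round sphere $T_x \cup \infty$. Gluing along the
common neck gives four families over $E$. We claim that the alternating
sum of their eta forms tends to zero, modulo exact forms. The argument
is that of Douglas--Wojciechowski \cite{DW}.

By (E2), we may use the conjugated operators $e^{\delta s}Fe^{-\delta
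s}$ for $t \geq 1$. By Lemma \ref{Lem_Neck}, which applies also to the
sphere, these have a spectral gap independent of $\ell$. Their geometry
is uniformly bounded, and the volume of the fibers is $O(\ell)$. So
Duhamel's expansion bounds each of the four integrands, for $t \geq
\ell$, by a polynomial in $t$ times $e^{-at}$, with $a>0$.

For $t \leq \ell$, cut every fiber at the middle of the neck. Each half
occurs in two of the four families, with opposite signs. Those two
superconnections agree within distance $\ell$ of that half. The Gaussian
off-diagonal estimate for heat kernels then bounds the alternating sum
by a polynomial in $\ell$ and $t^{-1}$ times $e^{-a\ell^2/t}$.
Integrating the two bounds over $t$ proves the claim.

The two families built on the round sphere are pulled back from $S^4$.
Their eta forms therefore vanish in degree $\dim E = 4m-1 > 4$. Hence
\[
\int_E \tilde\eta(F_R) - \int_E \tilde\eta(F_0 \ot U) \longrightarrow 0.
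\]

The corresponding correction terms differ by the integral of $\cs
\wedge (\ch\,R(\bV) - \ch\,U)$ over the total space of the inner
pieces. This total space has dimension $4m+3>8$. For $x \in B \x D_1$,
all data on it are independent of $b$, so they are pulled back from
dimension 8. For the other $x$, the map $\phi$ is constant near $x$ and
$\nabla'$ is flat there. A gauge transformation close to the identity
makes $\nabla'$ the product connection in the coordinates of $T_x$, and
this changes $\cs$ only by an exact form. Then all data are pulled back
from a ball in $\R^4$. Thus the integral vanishes.

Finally, deform the geometry of the family $F_0 \ot U$ to that pulled
back from $B$. Since $c_2(S^+) = -y$, property (E3) gives
\[
\int_E \hat\eta(F_0 \ot U) = w \int_X \ch\,U = d_R\, w. \qedhere
\]
\end{proof}

\begin{lem}\label{Lem_Interior}
The first term in \eqref{Eqn_Relative} is a multiple of $u^m[Z]$.
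\end{lem}

\begin{proof}
Let $c$ be the second Chern form of $\bV$. The term is a linear
combination of $\int_\cY c^{m+1}$ and $\int_\cY y\,c^m$. Represent $u$
by a form on $Z$ which vanishes near the boundary, and write $c = u + y
+ d\theta$. Stokes' theorem and $y^2=0$ give
\begin{align*}
\int_\cY c^{m+1} &= (m+1)\,u^m[Z] + \int_{\bdry\cY} \theta\,
c^{m-2}(c^2 + cy),\\
\int_\cY y\,c^{m} &= u^m[Z] + \int_{\bdry\cY} \theta\, c^{m-2}(cy).
\end{align*}

Write points of $\bdry\cY = E \x_B E$ as $(x,z)$, where $x$ is the
center. If $x \notin B \x D_1$, then $c$ is supported in the inner
piece and is pulled back from $\R^4$, while $y$ vanishes there. If $x
\in B \x D_1$ and $z$ lies outside a compact part of $B \x
\mathrm{int}\,D$, then $y=0$ and $c$ is pulled back from $S^4$. In both
cases $c^2 = cy = 0$.

So $c^2$ and $cy$ are supported in the interior of $B \x D \x D$. On
that set $c$ and $y$ are pulled back from $D \x D$. Both products have
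integral zero over $D \x D$, because $c$ is cohomologous to $y$ on $X
\x X$. Hence each has the form $d\xi$, with $\xi$ compactly supported
in the interior of $D \x D$. Then
\[
\int_{\bdry\cY} \theta\,c^{m-2}\,d\xi = \pm\int_{B \x D \x D}
(c-y)\,c^{m-2}\,\xi = 0,
\]
since the integrand has degree $4m+3$ and is pulled back from dimension
8.
\end{proof}

\subsection{Proof by adiabatic limit}

\begin{proof}[Proof of Theorem \ref{Thm_Signature}]
The left side of \eqref{Eqn_Relative} is independent of $\ell$. By the
two lemmas and the equation $u^m[Z]=0$, we obtain
\[
\ch_{2m}(I_R)[Z] = -d_R\, w \qquad (R = V, \ad).
\]
For $R=V$, Theorem \ref{Thm_Segre} now gives $w=0$. For $R=\ad$, we
then get $\ch_{2m}(I_\ad)[Z]=0$. The decomposable numbers vanish too.
So all Pontryagin numbers of $Z$ relative to $f$ are zero, and in
particular
\begin{equation}\label{Eqn_L}
L_m(Z,f)[Z]=0.
\end{equation}

Everything so far applies equally to the bundle with the orientation of
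its fibers reversed. Hence the number $\bar w$, defined like $w$ but
with $d^-$ in place of $d^+$, is also zero.

The vertical signature operator is the difference of $(d^*,\sqrt2\,d^-)$
and $(d^*,\sqrt2\,d^+)$. The cokernel of each of these is the trivial
line of constants. So augmenting them does not change their eta forms,
modulo exact forms.

Give the fibers constant volume, give $B$ a round metric, and let the
radius of $B$ tend to infinity. By \cite[Theorem 0.3]{Dai}, the eta
invariant of the odd signature operator of $E$ tends to a sum of three
terms. The first is the integral over $B$ of the vertical eta form,
multiplied by the $L$-form of $B$, which is constant. The second is the
eta invariant of $B$ with coefficients in the harmonic forms of the
fiber. It vanishes, because these form two trivial lines of opposite
parity. The third is a signature attached to the differentials of the
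Leray spectral sequence, which here degenerates.

In the same limit, the Chern--Simons integral which compares the
Levi-Civita $L$-form of $E$ with the framing $f$ tends to the one which
compares $\nabla$ with $\nabla'$. Indeed, the remaining transgression
terms are pulled back from $B$ or from $S^4$, so they vanish in top
degree. The signature theorem of Atiyah--Patodi--Singer \cite{APS}
therefore reads
\begin{equation}\label{Eqn_Defect}
\sigma(Z) - L_m(Z,f)[Z] = \pm\, 2^{2m-2}\,(w - \bar w) = 0.
\end{equation}
Together with \eqref{Eqn_L}, this gives $\sigma(Z)=0$.
\end{proof}

\begin{rem}
Equation \eqref{Eqn_Defect} is a rational statement, which may be of
separate interest: the stable framing of $E$ determined by a vertical
framing has signature defect zero.
\end{rem}

\section{Fibering over spheres}

\subsection{Statement of results}

\begin{thm}\label{Thm_Coboundary}
Assume Hypothesis \ref{Hyp_Bundle}. Then $\Sigma_\pi$ bounds a compact
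spin manifold $W$. If $k+4 = 4m-1$, then $W$ can be chosen so that its
signature and all its decomposable Pontryagin numbers vanish.
\end{thm}

\begin{cor}\label{Cor_Gromoll}
The $\alpha$-invariant vanishes on $\Gamma^n_{n-4}$ for all $n \geq
7$, and $\Gamma^{4m-1}_{4m-5} \cap bP_{4m} = 0$ for all $m \geq 2$. In
particular, $\Gamma^7_3=0$.
\end{cor}

\begin{thm}\label{Thm_NoFibering}
Let $k \geq 3$ and $\Sigma \in \Theta_{k+4}$. Suppose that
$\alpha(\Sigma) \neq 0$, or that $k+4=4m-1$ and $0 \neq \Sigma \in
bP_{4m}$. Then $(S^k \x S^4) \# \Sigma$ is not the total space of a
smooth $S^4$-bundle over $S^k$.
\end{thm}

\begin{thm}\label{Thm_Seven}
A closed smooth 7-manifold fibers smoothly over $S^3$, with fiber a
homotopy 4-sphere, if and only if it is diffeomorphic to $S^3 \x S^4$.
\end{thm}

We need one more published result. It is due to Eells--Kuiper \cite{EK}
for $m=2$ and to Brumfiel \cite{Brumfiel} in general.

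\begin{unthm}[Brumfiel]
Let $m \geq 2$. If all decomposable Pontryagin numbers of a closed spin
$4m$-manifold vanish, then its signature is divisible by
$8\,|bP_{4m}|$.
\end{unthm}

Recall also that the boundary of a compact parallelizable manifold
$P^{4m}$, if it is a homotopy sphere, is standard exactly when
$8\,|bP_{4m}|$ divides $\sigma(P)$ \cite{KM}.

\subsection{Proof of main theorems over spheres}

\begin{proof}[Proof of Theorem \ref{Thm_Coboundary}]
The fiber $X$ bounds a contractible smooth 5-manifold $\Delta$
\cite{Kervaire}. Let $C$ be the boundary connected sum of $S^k \x
\Delta$ and $\Sigma_\pi \x [0,1]$. Its boundary components are $E$ and
$\Sigma_\pi$. Put $W := Z \cup_E C$. It is spin, by Proposition
\ref{Prop_Z} and because $E$ has only one spin structure.

Suppose $k+4=4m-1$. Then $\sigma(W) = \sigma(Z) + \sigma(C) = 0$, by
Novikov additivity and Theorem \ref{Thm_Signature}. Since $C$ has
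reduced cohomology only in odd degrees, each $p_j(W)$ lifts to
$H^{4j}(W,C) = H^{4j}(Z,\bdry Z)$. So the decomposable Pontryagin
numbers of $W$ are multiples of $u^m[Z]$, which is zero by Theorem
\ref{Thm_Segre}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor_Gromoll}]
Every $\Sigma \in \Gamma^n_{n-4}$ is of the form $\Sigma_\pi$. So it
bounds $W$, and $\alpha(\Sigma)=0$ by spin bordism invariance.

Suppose in addition that $n=4m-1$ and that $\Sigma$ bounds a
parallelizable manifold $P$. The closed spin manifold $P \cup_\Sigma
-W$ has signature $\sigma(P)$, and its decomposable Pontryagin numbers
vanish. By Brumfiel's theorem, $\Sigma$ is standard. Finally, $\Theta_7
= bP_8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_NoFibering}]
Suppose $M = (S^k \x S^4) \# \Sigma$ is the total space of such a
bundle. The decomposition $\Diff(S^4) \simeq \mathrm{O}(5) \x
\Diff_\bdry(D^4)$ gives $M \cong S(\xi) \# \Sigma'$, for a vector
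bundle $\xi$ of rank 5 over $S^k$ and some $\Sigma' \in
\Gamma^{k+4}_k$. Let $W$ be the coboundary of $\Sigma'$ from Theorem
\ref{Thm_Coboundary}. Then $M$ bounds the spin manifold $W_1 := D(\xi)
\,\natural\, W$. Hence $\alpha(\Sigma) = \alpha(M) = 0$.

Now suppose $k+4=4m-1$ and $\Sigma = \bdry P$, with $P$ parallelizable.
Then $M$ also bounds $W_2 := (S^k \x D^5) \,\natural\, P$. The closed
spin manifold $W_2 \cup_M -W_1$ has signature $\sigma(P)$. Its
Pontryagin classes vanish on $W_2$, so they lift to $H^*(W_1,M)$. On
$W_1$ they are those of $W$, because $k$ is odd. So its decomposable
Pontryagin numbers vanish, and $\Sigma$ is standard by Brumfiel's
theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Seven}]
Let $E \to S^3$ be a smooth bundle whose fiber $X$ is a homotopy
4-sphere. The oriented frame bundle of $X$ is connected and has trivial
$\pi_2$. So $E$ has a vertically framed section, and a tubular
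neighborhood of it shows that Hypothesis \ref{Hyp_Bundle} holds. Thus
$E \cong (S^3 \x X) \# \Sigma_\pi$.

By Theorem \ref{Thm_Coboundary} and the proof of Corollary
\ref{Cor_Gromoll}, the sphere $\Sigma_\pi$ is standard. Removing a ball
from $\Delta$ gives an $h$-cobordism from $X$ to $S^4$. Its product
with $S^3$ is trivial, by the $h$-cobordism theorem. Therefore $E \cong
S^3 \x S^4$. The converse is clear.
\end{proof}

\begin{thebibliography}{CSS18}

\bibitem[ABK72]{ABK}
P.~Antonelli, D.~Burghelea, and P.~Kahn, \emph{The non-finite homotopy
type of some diffeomorphism groups}, Topology 11 (1972).

\bibitem[AHS78]{AHS}
M.~Atiyah, N.~Hitchin, and I.~Singer, \emph{Self-duality in
four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A
362 (1978).

\bibitem[APS75]{APS}
M.~Atiyah, V.~Patodi, and I.~Singer, \emph{Spectral asymmetry and
Riemannian geometry. I}, Math. Proc. Cambridge Philos. Soc. 77 (1975).

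\bibitem[Bar23]{Baraglia}
D.~Baraglia, \emph{Tautological classes of definite 4-manifolds}, Geom.
Topol. 27 (2023).

\bibitem[BC89]{BC}
J.-M.~Bismut and J.~Cheeger, \emph{$\eta$-invariants and their
adiabatic limits}, J. Amer. Math. Soc. 2 (1989).

\bibitem[Bru68]{Brumfiel}
G.~Brumfiel, \emph{On the homotopy groups of $BPL$ and $PL/O$}, Ann. of
Math. 88 (1968).

\bibitem[Cer70]{Cerf}
J.~Cerf, \emph{La stratification naturelle des espaces de fonctions
diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie},
Publ. Math. IH\'ES 39 (1970).

\bibitem[CSS18]{CSS}
D.~Crowley, T.~Schick, and W.~Steimle, \emph{The Gromoll filtration,
Toda brackets and positive scalar curvature}, J. Topol. 11 (2018).

\bibitem[Dai91]{Dai}
X.~Dai, \emph{Adiabatic limits, nonmultiplicativity of signature, and
Leray spectral sequence}, J. Amer. Math. Soc. 4 (1991).

\bibitem[Don83]{Donaldson}
S.~Donaldson, \emph{An application of gauge theory to four-dimensional
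topology}, J. Differential Geom. 18 (1983).

\bibitem[Don02]{DonaldsonFloer}
S.~Donaldson, \emph{Floer homology groups in Yang--Mills theory},
Cambridge University Press, 2002.

\bibitem[DK90]{DK}
S.~Donaldson and P.~Kronheimer, \emph{The geometry of four-manifolds},
Oxford University Press, 1990.

\bibitem[DW91]{DW}
R.~Douglas and K.~Wojciechowski, \emph{Adiabatic limits of the
$\eta$-invariants: the odd-dimensional Atiyah--Patodi--Singer problem},
Comm. Math. Phys. 142 (1991).

\bibitem[EK62]{EK}
J.~Eells and N.~Kuiper, \emph{An invariant for certain smooth
manifolds}, Ann. Mat. Pura Appl. 60 (1962).

\bibitem[Far71]{Farrell}
F.~T.~Farrell, \emph{The obstruction to fibering a manifold over a
circle}, Indiana Univ. Math. J. 21 (1971/72).

\bibitem[FL01]{FL}
P.~Feehan and T.~Leness, \emph{$\mathrm{PU}(2)$ monopoles and links of
top-level Seiberg--Witten moduli spaces}, J. Reine Angew. Math. 538
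(2001).

\bibitem[FU84]{FU}
D.~Freed and K.~Uhlenbeck, \emph{Instantons and four-manifolds},
Springer, 1984.

\bibitem[Gro66]{Gromoll}
D.~Gromoll, \emph{Differenzierbare Strukturen und Metriken positiver
Kr\"ummung auf Sph\"aren}, Math. Ann. 164 (1966).

\bibitem[Hat83]{Hatcher}
A.~Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3) \simeq
\mathrm{O}(4)$}, Ann. of Math. 117 (1983).

\bibitem[Ker69]{Kervaire}
M.~Kervaire, \emph{Smooth homology spheres and their fundamental
groups}, Trans. Amer. Math. Soc. 144 (1969).

\bibitem[KM63]{KM}
M.~Kervaire and J.~Milnor, \emph{Groups of homotopy spheres. I}, Ann.
of Math. 77 (1963).

\bibitem[Kha08]{Khan}
Q.~Khan, \emph{On fibering and splitting of 5-manifolds over the
circle}, Topology Appl. 156 (2008), 284--299.

\bibitem[MP97]{MP}
R.~Melrose and P.~Piazza, \emph{Families of Dirac operators, boundaries
and the $b$-calculus}, J. Differential Geom. 46 (1997).

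\bibitem[PT95]{PT}
V.~Pidstrigach and A.~Tyurin, \emph{Localisation of the Donaldson
invariants along Seiberg--Witten classes}, arXiv:dg-ga/9507004.

\bibitem[Ver26]{Verjovsky}
A.~Verjovsky, \emph{Conditional consequences of the proposed exotic
four-spheres for four-manifolds and solenoids}, arXiv:2612.09805.

\bibitem[Wal69]{Wall}
C.~T.~C.~Wall, \emph{Non-additivity of the signature}, Invent. Math. 7
(1969).

\bibitem[Wat18]{Watanabe}
T.~Watanabe, \emph{Some exotic nontrivial elements of the rational
homotopy groups of $\Diff(S^4)$}, arXiv:1812.02448.

\bibitem[Wei93]{WeissPinch}
M.~Weiss, \emph{Pinching and concordance theory}, J. Differential Geom.
38 (1993).

\end{thebibliography}

\end{document}
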